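\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage{float,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\ARRIVAL}{\textnormal{\textsc{Arrival}}}
\newcommand{\RF}{\textnormal{\textsc{Random-Facet}}}
\newcommand{\Play}{\textnormal{\textsc{Play}}}
\newcommand{\Draw}{\textnormal{\textsc{Draw}}}
\newcommand{\e}{\mathbf e}
\floatstyle{ruled}
\newfloat{algorithm}{tbp}{loa}
\floatname{algorithm}{Algorithm}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\LARGE\bfseries Every Deterministic Pivot Rule Is Slower than\\[3pt]
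Random-Facet on Abstract Cubes\par}
\end{center}

\begin{abstract}
In an acyclic unique sink orientation of the $n$-cube, a pivot rule follows outgoing edges until it reaches the sink. The randomized rule Random-Facet does so in $2^{O(\sqrt n)}$ expected steps. We prove that every deterministic rule takes $2^{\Omega(\sqrt{n\log n})}$ steps on some orientation, even if it has unlimited memory and computing power and may switch several outgoing coordinates at once. The best lower bound previously known for all such rules was $n^{\Omega(\log n)}$. The hard orientations come from monotone contractions in the maximum norm, whose fixed points can be approximated with polynomially many evaluations by other methods.
\end{abstract}

\section{Introduction}\label{sec:intro}

Orient the edges of the cube $\{0,1\}^n$ so that there is no directed cycle and every face contains exactly one sink. Such an \emph{acyclic unique sink orientation} (AUSO) records which switches improve a strategy in a game with $n$ binary decisions, or which pivots improve a linear objective on a deformed cube~\cite{hoke1988,szabo2001}. A walker who sees only the edges at the vertices it visits wants to reach the sink. A short route always exists: in the face spanned by the current vertex and the sink, some edge leaves the current vertex, and it leads one step closer. Recognizing that edge is the difficulty. In the Klee--Minty cube~\cite{klee1972}, coordinate $i$ is outgoing at $x$ when $x_i+\dots+x_n$ is odd. Starting from $(0,\ldots,0,1)$, the rule that switches the smallest outgoing coordinate visits all $2^n$ vertices, while the rule that switches the largest finishes in one step. Examples of this kind defeat one rule at a time, and leave open whether a sufficiently clever rule is always fast.

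We consider all deterministic rules together. Write $O(x)\subseteq[n]$ for the set of coordinates whose edges leave $x$. An \emph{improvement rule} is any function that takes the vertices $x^1,\ldots,x^t$ visited so far, together with the sets $O(x^1),\ldots,O(x^t)$, and selects a nonempty subset of $O(x^t)$. One \emph{step} switches the selected coordinates, and the walk ends at the sink. A \emph{pivot rule} selects a single coordinate in each step. No restriction is placed on the time or memory used to make the selection. Our main result is the following.

\begin{theorem}\label{thm:main}
For every deterministic improvement rule and every starting vertex, there is an acyclic unique sink orientation of the $n$-cube on which the rule takes $2^{\Omega(\sqrt{n\log n})}$ steps. The orientation is induced by a monotone contraction system with factor $q$, where $1/(1-q)=2^{O(\sqrt{n\log n})}$. The implied constants do not depend on the rule.
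\end{theorem}

Monotone contraction systems are defined in Section~\ref{sec:policies}. The randomized pivot rule \RF\ takes at most $e^{2\sqrt n}$ expected steps on every AUSO~\cite{gartner2002}, so no deterministic rule comes within a polynomial of its guarantee. We also extend the lower bound to walks that may restart a limited number of times at arbitrary vertices (Theorem~\ref{thm:restart}).

\subsection{Complexity and previous bounds}\label{sec:prior}

Subexponential randomized pivoting goes back to Kalai~\cite{kalai1992} and to Matou\v{s}ek, Sharir, and Welzl~\cite{msw1996}. G\"artner~\cite{gartner2002} analyzed \RF\ on abstract cubes, and Hansen and Zwick~\cite{hansen2026} recently improved the upper bound. Matou\v{s}ek~\cite{matousek1994} showed that an exponent of order $\sqrt n$ is necessary for \RF. The rule that follows a random outgoing edge is slower: improving on Matou\v{s}ek and Szab\'o~\cite{matousek2006}, Hansen and Zwick~\cite{hansen2016} proved a lower bound of $2^{\Omega(\sqrt{n\log n})}$ for it.

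Exponential lower bounds are known for many individual deterministic rules. On abstract cubes, Schurr and Szab\'o~\cite{schurr2005} treated the rule that switches all outgoing coordinates, and Thomas~\cite{thomas2017} treated the history-based rules of Cunningham, Johnson, and Zadeh. Several rules have hard instances that are explicit games or linear programs~\cite{friedmann2011,disser2023}, and Disser, Loho, Maat, and Mosis~\cite{disser2025} obtained lower bounds for whole classes of ranking-based rules. These constructions use the form of the rules they defeat.

Much less is known for arbitrary rules. Szab\'o and Welzl~\cite{szabo2001} asked how many vertices an algorithm must inspect when it may choose them freely. Schurr and Szab\'o~\cite{schurr2004} proved a deterministic lower bound of $\Omega(n^2/\log n)$, and Balig\'acs, Disser, and Mosis~\cite{baligacs2026} recently proved $n^{\Omega(\log n)}$, even for randomized algorithms. To our knowledge, the latter was also the best lower bound valid for all deterministic pivot rules. Theorem~\ref{thm:main} concerns fewer algorithms and gives a much larger bound. G\"artner~\cite{gartner1995} separated deterministic from randomized algorithms for abstract optimization problems, which need not have unique local optima in faces. That property is the main constraint on our adversary.

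\subsection{Walks and contractions}\label{sec:contraction-prior}

Several problems defined by long walks have recently been solved without following the walk. Building on a reduction of Haslebacher~\cite{haslebacher2025}, Fan and Kim~\cite{fan2026} gave a polynomial-time algorithm for \ARRIVAL~\cite{dohrau2017} by computing the fixed point of a monotone $\ell_1$-contraction. Polynomial-time algorithms are now known for contractions in the maximum norm~\cite{openai2026,fearnley2026}, which cover simple stochastic games, and in every fixed $\ell_p$ norm~\cite{fan2026lp}. All of them work with numerical values.

Unique sink orientations are the combinatorial structure these problems share. \ARRIVAL\ and simple stochastic games both reduce to the P-matrix linear complementarity problem~\cite{haslebacher2026,gartner2005}, and hence to sink-finding in a possibly cyclic orientation~\cite{stickney1978}. One may therefore ask whether the new algorithms have a counterpart that simply follows improving switches. Theorem~\ref{thm:main} shows that there is no deterministic one, even for acyclic orientations induced by monotone contractions. On the same instances, the algorithm of~\cite{openai2026} approximates the optimal values with a number of function evaluations polynomial in $n$ and the number of requested bits.

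The theorem has definite limits. It does not cover randomized rules, algorithms that inspect vertices freely, or rules that read the value vectors of the contraction. Our contractions have superpolynomially long descriptions, so we obtain no lower bound for explicitly given games or linear programs. The complexity of the P-matrix problem is not settled here.

\subsection{Technical overview}\label{sec:overview}

We answer the rule adaptively and construct the orientation afterwards. Call a coordinate \emph{open} while we declare it outgoing, and \emph{closed} otherwise. Closing each coordinate as soon as it is switched is consistent, but ends the walk within $n$ steps. To continue, we reopen most coordinates and keep only a small \emph{lock} closed. Every relevant earlier vertex must differ from the lock in a coordinate that was open at that vertex. Hiding the sink in an untouched face is an idea of Schurr and Szab\'o~\cite{schurr2004}. Our locks are themselves reopened later, so each coordinate can be used many times.

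\emph{Finding small locks.} The adversary follows a recursion tree of depth $L$ and branching factor $K$. After running its children, a call at level $\ell$ closes switched coordinates until their number is proportional to $\ell n/L$. A call $g$ levels lower closed fewer coordinates. Hence $\Omega(gn/L)$ of the newly switched coordinates were open in the lower call, and each differs from its value there either before or after the switch. There are at most $K^{g+1}$ such lower calls to consider. Both the separation and the logarithm of their number are linear in $g$, so two random samples of size $O(L\log K)$ handle every $g$ at once. We can afford one lock per level when $L^2\log K=O(n)$. With $K=n^{\Omega(1)}$, the walk has length at least $K^L=2^{\Omega(\sqrt{n\log n})}$.

\emph{Completing the orientation.} Answers that are consistent in pairs need not extend to an AUSO. We assign a vector of priorities to each visited vertex, so that between any two vertices the priority increases most in a coordinate that separates them. Lipschitz extension then supplies a contraction. To serve one lock, an earlier vertex can raise its priorities where it agrees with that lock, but this spoils those coordinates for subsequent locks. It must serve up to $KL$ locks, whose total size far exceeds $n$. We therefore choose a random vertex $z$ after the walk has ended. A single adjustment determined by $z$ serves all but a few locks of each earlier vertex. The local lemma lets us thin the locks so that the remaining ones can be served individually.

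Section~\ref{sec:model} reduces the construction of an orientation to that of priorities. Section~\ref{sec:walk} describes the adversary and proves Theorem~\ref{thm:main}. Section~\ref{sec:restart} treats restarts.

\section{Monotone contractions and cube orientations}\label{sec:model}

\subsection{Policies and values}\label{sec:policies}

We use Denardo's model of dynamic programming~\cite{denardo1967}, with two actions in each state. A \emph{monotone contraction system} with factor $q\in(0,1)$ consists of functions $f_{i,b}\colon\mathbb R^n\to\mathbb R$, for $i\in[n]$ and $b\in\{0,1\}$, that are nondecreasing in each variable and $q$-Lipschitz in the maximum norm. For a \emph{policy} $x\in\{0,1\}^n$, the map $F_x=(f_{i,x_i})_{i\in[n]}$ has a unique fixed point $V^x$, its \emph{value}. The \emph{advantage} of switching coordinate $i$ is
\[
 \alpha_i(x)=f_{i,1-x_i}(V^x)-V^x_i.
\]
Put $i\in O(x)$ if $\alpha_i(x)>0$, or if $\alpha_i(x)=0$ and $x_i=0$. Inequalities between vectors are read in every coordinate, and $\e_i$ is the $i$th unit vector. The next lemma is standard.

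\begin{lemma}\label{lem:auso}
The sets $O(x)$ define an acyclic unique sink orientation.
\end{lemma}
\begin{proof}
Let $x'$ be obtained from $x$ by switching $i$. Then $F_{x'}(V^x)=V^x+\alpha_i(x)\e_i$. Iterating the monotone map $F_{x'}$ shows that $V^{x'}\ge V^x+\alpha_i(x)\e_i$ if $\alpha_i(x)\ge0$, and gives the reverse inequality if $\alpha_i(x)\le0$. Thus $\alpha_i(x)$ has the sign of $V^{x'}_i-V^x_i$, and $\alpha_i(x')$ has the opposite sign. Each edge therefore leaves exactly one of its endpoints. Along a directed edge the pair $(\sum_jV^x_j,\sum_jx_j)$ increases lexicographically, so there is no cycle and every face has a sink.

The value of a sink of a face is a fixed point of the contraction that uses $\max\{f_{i,0},f_{i,1}\}$ in the free coordinates and the prescribed function in the others. Two sinks of the same face thus have equal values. In a coordinate where they differ, both advantages are zero, so that coordinate is outgoing at one of them. This is a contradiction.
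\end{proof}

\subsection{Interpolating a walk}\label{sec:interpolation}

A \emph{record} is a sequence of pairs $(x^t,O_t)$, $1\le t\le T$, with $x^t\in\{0,1\}^n$ and $O_t\subseteq[n]$. Vectors $\varphi^1,\ldots,\varphi^T\in\{0,\ldots,B\}^n$ are \emph{priorities} for the record if, whenever $s<t$, every coordinate $i$ maximizing $\varphi^t_i-\varphi^s_i$ satisfies
\begin{equation}\label{eq:priority}
 x^s_i\ne x^t_i,\qquad i\in O_s,\qquad i\notin O_t.
\end{equation}

\begin{lemma}\label{lem:interpolation}
If a record has priorities, there is a monotone contraction system with factor $q=1-1/((3B+2)T)$ in which $\alpha_i(x^t)=1$ for $i\in O_t$ and $\alpha_i(x^t)=-1$ for $i\notin O_t$.
\end{lemma}
\begin{proof}
Let $M=3B+2$ and $V^t_i=3\varphi^t_i+Mt$. We prescribe the value of $f_{i,b}$ at $V^t$ to be
\[
 w^t_{i,b}=V^t_i+
 \begin{cases}
  0,&b=x^t_i,\\
  1,&b\ne x^t_i\text{ and }i\in O_t,\\
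  -1,&b\ne x^t_i\text{ and }i\notin O_t.
 \end{cases}
\]
Fix $s<t$ and let $\Delta=\max_j(V^t_j-V^s_j)\le MT$. We claim that
\begin{equation}\label{eq:lipschitz}
 0\le w^t_{i,b}-w^s_{i,b}\le\Delta-1\le q\Delta.
\end{equation}
The first inequality holds because $V^t_i-V^s_i\ge2$. If $i$ does not attain $\Delta$, then $V^t_i-V^s_i\le\Delta-3$, which gives the second. If $i$ attains $\Delta$, then~\eqref{eq:priority} gives $w^t_{i,b}-w^s_{i,b}=\Delta-1$ for both values of $b$.

Now apply a monotone form of McShane's extension formula~\cite{mcshane1934}:
\[
 f_{i,b}(V)=\min_{1\le t\le T}\Bigl(w^t_{i,b}+q\max\bigl\{0,\max_j(V_j-V^t_j)\bigr\}\Bigr).
\]
These functions are nondecreasing and $q$-Lipschitz, and~\eqref{eq:lipschitz} shows that $f_{i,b}(V^t)=w^t_{i,b}$. Hence $V^t$ is the value of $x^t$, and the advantages are as stated.
\end{proof}

\section{Constructing a long walk}\label{sec:walk}

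Fix a deterministic improvement rule and a starting vertex. Let $\kappa$ be the largest integer with $2\cdot10^6\,\kappa\,2^{12\kappa}\le n$, and assume that $n$ is large enough for $\kappa\ge2$. Set
\begin{equation}\label{eq:parameters}
 K=2^\kappa,\qquad J=K^3,\qquad L=K^6,\qquad
 p=\frac1{100L},\qquad h=2pn=\frac n{50L}.
\end{equation}
Then
\begin{equation}\label{eq:estimates}
 ph\ge400\kappa,\qquad h\ge40000\,\kappa L\ge K+1,\qquad
 \kappa L=\Theta\bigl(\sqrt{n\log n}\bigr).
\end{equation}

\subsection{The adversary}\label{sec:adversary}

The adversary keeps a stack of pairwise disjoint sets of coordinates, called \emph{groups}. A coordinate is closed if it belongs to a group and open otherwise. The open coordinates are the ones reported as outgoing, so a coordinate keeps its value as long as it stays closed. The \emph{calls} are the nodes of a complete ordered $K$-ary tree, with leaves at level $0$ and the root at level $L$. We run Algorithm~\ref{alg:play} on the root with an empty stack. The procedure $\Draw(c,Q)$, defined below, returns a random subset of $Q$ of size at most $h$.

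\begin{algorithm}[t]
\caption{The adversary, $\Play(c)$, for a call $c$ at level $\ell$}\label{alg:play}
\small
\begin{enumerate}[label={\scriptsize\arabic*:},leftmargin=2.2em,itemsep=1.5pt,parsep=0pt,topsep=3pt]
\item Let $\Sigma_c$ be the current stack
\item \textbf{for each} child $b$ of $c$, in order, \textbf{do}
\item \quad Run $\Play(b)$, and let $E_b$ be the set of exits of $b$ and its earlier siblings
\item \quad Reset the stack to $\Sigma_c$ and push the group $G_b=D_b\cup E_b$
\item \textbf{end for}
\item Let $Q$ be the set of open coordinates; $C\gets\Draw(c,Q)$; push $C$; $P\gets\varnothing$
\item \textbf{while} $|P|\le21h\ell$ \textbf{do}
\item \quad Report the open coordinates as outgoing at the current vertex
\item \quad Switch the set $Y$ selected by the rule; push $Y$; $P\gets P\cup Y$
\item \textbf{end while}
\item Let the \emph{exit} $e_c$ be the smallest coordinate of the last set $Y$
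\item Let the \emph{lock} be $D_c=C\cup\Draw(c,P\setminus\{e_c\})$, and \textbf{return}
\end{enumerate}
\end{algorithm}

The reports form a record $(x^t,O_t)$, $1\le t\le T$. The iterations of the while loop of $c$ are its \emph{own steps}. Let $u^c$ be the vertex at which the last own step begins, let $I_c$ be the set of coordinates closed at that moment, and let $y^c$ be the vertex at which that step ends. A coordinate $i\notin I_c$ is open, with value $u^c_i$, at every report made in the own steps of $c$. The sets $D_c$ and $E_c$ are disjoint, and $|D_c|\le2h$ and $|G_c|\le3h$. While $G_c$ is on the stack, its coordinates have their values in $y^c$.

The \emph{list} $\Lambda(a)$ of a call $a$ consists of the nonroot calls on the path from $a$ to the root, including $a$, together with their later siblings. We order it by time of return. These are the calls whose groups will separate later vertices from the own steps of $a$. The \emph{gap} of $c\in\Lambda(a)$ is the level of $c$ minus the level of $a$. Gaps are nondecreasing along the list and each occurs at most $K$ times, so $|\Lambda(a)|\le KL$. Conversely, a given call has gap $g$ in at most $K^{g+1}$ lists. We say that $c\in\Lambda(a)$ is \emph{near} for $a$ if its gap is at most $J$, and \emph{far} otherwise.

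For $c\in\Lambda(a)$ of gap at least one, let $N(a,c)$ be the union of
\begin{itemize}[itemsep=0pt]
\item the set $I_a$;
\item the exits of $a$ and all its siblings;
\item the coordinates lying in the locks of two or more near calls that precede $c$ in $\Lambda(a)$.
\end{itemize}
This set is known before the first draw of $c$. A \emph{separator} for $(a,c)$ is a coordinate
\[
 i\in D_c\setminus N(a,c)\qquad\text{with}\qquad y^c_i\ne u^a_i.
\]

To execute $\Draw(c,Q)$ at the current vertex $x$, choose $R\subseteq[n]$ by including each coordinate independently with probability $p$, condition on the following three properties, and return $R\cap Q$.
\begin{enumerate}[label=(R\arabic*),itemsep=2pt]
\item $|R|\le h$.
\item For every $a$ for which $c$ is near, $R$ contains at most $h/K$ coordinates from the union of the locks of the calls preceding $c$ in $\Lambda(a)$.
\item Suppose that $c\in\Lambda(a)$ has gap $g\ge1$ and that
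\begin{equation}\label{eq:pool}
 A=\{i\in Q\setminus N(a,c):x_i\ne u^a_i\}
\end{equation}
has at least $3hg$ elements. Then, for every choice of at most $g$ calls preceding $c$ in $\Lambda(a)$, the set $R$ contains at least $128\kappa g$ elements of $A$ outside their locks.
\end{enumerate}

\begin{lemma}\label{lem:draw}
Whatever the past, an unconditioned sample satisfies \textnormal{(R1)--(R3)} with probability at least $1/2$. Consequently, for any set $X$ determined before a draw, the conditional probability that the draw returns a superset of $X$ is at most $(2p)^{|X|}$.
\end{lemma}
\begin{proof}
A binomial variable $Z$ of mean $\mu$ satisfies $\Pr(Z\ge2\mu)\le e^{-\mu/3}$, $\Pr(Z\le\mu/2)\le e^{-\mu/8}$, and $\Pr(Z\ge r)\le2^{-r}$ for $r\ge6\mu$; see~\cite[Chapter~4]{mitzenmacher2005}. Thus (R1) fails with probability at most $e^{-h/6}$.

In (R2) there are at most $K(J+1)\le2K^4$ preceding locks, each of size at most $2h$. The expected number of sampled coordinates in their union is at most $4phK^4\le h/(6K)$. At most $2K^{J+1}$ calls $a$ are involved, so (R2) fails with probability at most $2K^{J+1}2^{-h/K}$.

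In (R3), removing $g$ locks leaves at least $hg$ elements of $A$. The expected number sampled is at least $400\kappa g$, so fewer than $128\kappa g$ are sampled with probability at most $e^{-50\kappa g}\le K^{-50g}$. There are at most $K^{g+1}$ choices of $a$ and $(KL+1)^g\le K^{8g}$ choices of locks. Hence (R3) fails with probability at most $\sum_{g\ge1}K^{-40g}$.

By~\eqref{eq:estimates}, each of the three bounds is below $1/6$. For nonempty $X$, the probability in the last assertion is therefore at most $2p^{|X|}\le(2p)^{|X|}$.
\end{proof}

\subsection{Separation from earlier vertices}\label{sec:separation}

The next lemma holds for every outcome of the draws.

\begin{lemma}[Many separators]\label{lem:separators}
Every reported set $O_t$ is nonempty, and $K^L\le T\le2nK^L$. If $c\in\Lambda(a)$ has gap $g\ge1$, then for every choice of at most $g$ calls preceding $c$ in $\Lambda(a)$, there are at least $128\kappa g$ separators for $(a,c)$ outside their locks.
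\end{lemma}
\begin{proof}
At a report, the stack holds at most $L$ groups of the form $G_b$, one set $C$, and at most $21hL$ switched coordinates. In total at most $25hL<n$ coordinates are closed. Each call makes between one and $n$ own steps, and there are between $K^L$ and $2K^L$ calls. This proves the first assertion.

Let $c$ have level $\ell$ and parent $v$, and let $P$ be the final set of coordinates switched in its own steps. Then $|P|>21h\ell$. The groups of $\Sigma_v$ stay on the stack throughout $v$, so they do not meet $P$. The path from $v$ down to $a$ has $g+2$ nodes, each contributing at most one group $G_b$ to the stack at the last report of $a$. Therefore
\[
 |P\cap I_a|\le3h(g+2)+h+21h(\ell-g).
\]
The exits in $N(a,c)$, together with $e_c$, number at most $K+1\le h$. At most $K(g+1)$ calls precede $c$ in $\Lambda(a)$. By (R2), each near one among them shares at most $2h/K$ coordinates of its lock with the earlier locks in the list. The third part of $N(a,c)$ thus has at most $2h(g+1)$ elements. Combining these bounds,
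\[
 \bigl|P\setminus(N(a,c)\cup\{e_c\})\bigr|>21hg-5hg-10h\ge6hg.
\]
Each coordinate counted here belongs to the set $Q$ of both draws of $c$, and is switched exactly once between them. It therefore differs from its value in $u^a$ at one of the two draws. For at least one draw, the set~\eqref{eq:pool} has at least $3hg$ elements, and (R3) applies. The coordinates returned by that draw do not change before $c$ returns, so those supplied by (R3) are separators.
\end{proof}

\subsection{Exceptional locks and thinning}\label{sec:thinning}

Let $z\in\{0,1\}^n$ be uniformly random and independent of the draws. A separator $i$ for $(a,c)$ is \emph{aligned} if $y^c_i=z_i$. There are too many pairs $(a,c)$ for a union bound to give aligned separators for all of them. We can, however, bound the number of failures in every list.

\begin{lemma}[Few exceptions]\label{lem:exceptions}
There are an outcome of the draws and a vertex $z$ with the following property. Every call $a$ has a set $\mathcal X(a)$ of fewer than $J$ far calls such that, for each far $c\in\Lambda(a)\setminus\mathcal X(a)$ of gap $g$, at least $16\kappa g$ aligned separators for $(a,c)$ lie outside the locks of all members of $\mathcal X(a)$.
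\end{lemma}
\begin{proof}
For each $a$, start with the empty set and repeatedly add a far call that violates the conclusion. Suppose that the process reaches a set $\mathcal X$ of size $J$. Then every $c\in\mathcal X$, of gap $g_c$, has fewer than $\tau_c=16\kappa g_c$ aligned separators outside the locks of the other members of $\mathcal X$. We bound the probability of this event for fixed $a$ and $\mathcal X$. The tree and the lists are not random, so we may then take a union bound.

For $c\in\mathcal X$, let $H_c$ be the increasing sequence of the first $8\tau_c$ separators for $(a,c)$ outside the locks of the members of $\mathcal X$ that precede $c$. It exists by Lemma~\ref{lem:separators}, since $g_c>J$, and it is determined when $c$ returns. As $H_c\subseteq D_c$, these sequences are pairwise disjoint. If the event occurs, at least $7\tau_c$ entries of $H_c$ are either unaligned or returned by a draw of a later member of $\mathcal X$.

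A \emph{pattern} selects $7\tau_c$ positions in each $H_c$ and gives each selected position a label. The label is either ``unaligned'' or one of the at most $2J$ draws of later members of $\mathcal X$. Consider a pattern with $j$ labels of the first kind and $j'$ of the second. For each draw, the coordinates it is required to return are distinct and are determined before it takes place. Applying Lemma~\ref{lem:draw} in order of time, all these requirements are met with probability at most $(2p)^{j'}$. Given all the draws, the other $j$ requirements concern distinct coordinates of $z$ and are met with probability $2^{-j}$. Summing over patterns bounds the probability of the event by
\[
 \prod_{c\in\mathcal X}\binom{8\tau_c}{\tau_c}\Bigl(\frac12+4Jp\Bigr)^{7\tau_c}
 \le\prod_{c\in\mathcal X}\bigl(8e\cdot0.55^7\bigr)^{\tau_c}
 \le\prod_{c\in\mathcal X}2^{-\tau_c}
 \le K^{-16J^2}=K^{-16L}.
\]
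There are at most $2K^L(KL)^J=2K^{L+7J}<K^{16L}$ pairs $(a,\mathcal X)$. With positive probability, every process therefore stops with fewer than $J$ calls.
\end{proof}

Fix such an outcome, the vertex $z$, and the sets $\mathcal X(a)$. A call $c\in\Lambda(a)$ is \emph{marked} for $a$ if it is near or belongs to $\mathcal X(a)$. A separator may still lie in the lock of one earlier near call. We remove this interference by passing to subsets of the locks. The subsets affect only the priorities; the record remains unchanged.

\begin{lemma}\label{lem:thinning}
There are sets $S_c\subseteq D_c$ such that every pair $(a,c)$ of gap at least one has a separator $i\in S_c$ with the following property.
\begin{enumerate}[label=\textnormal{(\alph*)},itemsep=0pt]
\item If $c$ is marked for $a$, then $i\notin S_{c'}$ for every marked $c'$ preceding $c$ in $\Lambda(a)$.
\item If $c$ is unmarked for $a$, then $i$ is aligned and $i\notin S_{c'}$ for every marked $c'\in\Lambda(a)$.
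\end{enumerate}
\end{lemma}
\begin{proof}
For every $c$, put each element of $D_c$ in $S_c$ with probability $1/2$, making all choices independently. Consider a pair $(a,c)$ of gap $g\ge1$. If $c$ is marked, Lemma~\ref{lem:separators} gives $16\kappa g$ separators outside the locks of the members of $\mathcal X(a)$ preceding $c$. Indeed, there are no such members when $c$ is near, and fewer than $J<g$ when $c$ is far. If $c$ is unmarked, take $16\kappa g$ separators from Lemma~\ref{lem:exceptions}. By the definition of $N(a,c)$, each chosen separator lies in the lock of at most one near call $c'$ preceding $c$. It has the required property if it is put in $S_c$ and, when $c'$ exists, left out of $S_{c'}$. These events are independent for distinct separators, so the pair fails with probability at most
\[
 (3/4)^{16\kappa g}\le K^{-6g}.
\]

We use the general form of the Lov\'asz local lemma~\cite[Lemma~5.1.1]{alon2016}. It states that finitely many events determined by independent variables can all be avoided if there are weights $\omega_{\mathcal E}\in[0,1)$ with
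\[
 \Pr(\mathcal E)\le\omega_{\mathcal E}\prod_{\mathcal E'}(1-\omega_{\mathcal E'}),
\]
where the product runs over the other events sharing a variable with $\mathcal E$. Attach the choices defining $S_c$ to the parent of $c$. Failure of a pair $(a,c)$ of gap $g$ depends only on variables attached to the $g+1$ nearest proper ancestors of $a$. Give this event weight $K^{-5g}$. A given node is involved in at most $2K^{g+1}\cdot K\le K^{4g}$ events of gap $g$. The total weight of the events involving it is thus at most $\sum_{g\ge1}K^{-g}\le1/2$. For an event of gap $g$, the product above is therefore at least $2^{-(g+1)}\ge K^{-g}$, and the condition holds.
\end{proof}

\subsection{Assigning priorities}\label{sec:priorities}

Fix the sets $S_c$, and let $W=2KL+2$ and $U=4W+8$. Give each coordinate $i$ of a group $G_c$ the \emph{offset}
\[
 \theta_c(i)=
 \begin{cases}
  2W+3,&i\in S_c\text{ and }y^c_i=z_i,\\
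  2W+2,&i\in S_c\text{ and }y^c_i\ne z_i,\\
  W+1,&i\in E_c,\\
  0,&i\in D_c\setminus S_c.
 \end{cases}
\]
Coordinates in the groups $C$ and $Y$ have offset zero. If $i$ is closed at report $s$, and the groups below its own contain $k$ coordinates in total, let $\varphi^s_i$ be $U(n-k)$ plus its offset.

Now suppose that $i$ is open at report $s$, made in an own step of $a$. A marked call $c\in\Lambda(a)$ \emph{covers} $i$ if $x^s_i=y^c_i$ and either $i\in S_c$, or $c$ has gap zero and $i\in E_c$. Write $\beta_r=2(KL-r)+4$ for $1\le r\le KL$, so that $4\le\beta_r\le W$. Define $\varphi^s_i$ by the first case that applies:
\begin{equation}\label{eq:open}
 \varphi^s_i=
 \begin{cases}
  2W+3,&\text{a call of gap zero covers }i,\\
  \beta_r,&\text{the first call covering $i$ is the $r$th member of }\Lambda(a),\\
  2,&x^s_i=z_i,\\
  0,&\text{otherwise}.
 \end{cases}
\end{equation}
All offsets and all priorities of open coordinates lie in $[0,U/2)$. Priorities of closed coordinates lie in $[U,U(n+1)]$.

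\begin{lemma}\label{lem:priorities}
The vectors $\varphi^1,\ldots,\varphi^T$ are priorities for the record.
\end{lemma}
\begin{proof}
Let $s<t$ be reports made in own steps of $a$ and $a'$. We first identify a common bottom part $\Sigma$ of the two stacks, and the group $G$ directly above it at time $t$. If $a=a'$, let $\Sigma$ be the whole stack at time $s$; then $G$ is the set switched in step $s$. Otherwise let $v$ be the lowest common ancestor of $a$ and $a'$, which may be $a'$ but is not $a$. Let $c$ be the last child of $v$ that has returned by time $t$. Then $c\in\Lambda(a)$, and we take $\Sigma=\Sigma_v$ and $G=G_c$.

The group $G$ contains a coordinate open at time $s$. This is clear if $a=a'$. Otherwise we can use $e_a$ when $c$ has gap zero, and any separator when the gap is positive. Let $k$ be the number of coordinates in $\Sigma$. On $G\cap O_s$ we have
\[
 \varphi^t_i-\varphi^s_i>U(n-k)-U/2.
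\]
Every other coordinate has a difference below this threshold. On $\Sigma$ the difference is zero. On $G\setminus O_s$ we have $\varphi^s_i\ge U$. Outside $\Sigma$ and $G$, the value $\varphi^t_i$ itself is below the threshold. Hence every maximizer belongs to $G\cap O_s$, and in particular is not in $O_t$.

It remains to show that every maximizer has different values in $x^s$ and $x^t$. If $a=a'$, all coordinates of $G$ do. Otherwise $x^t$ agrees with $y^c$ on $G_c$, and a maximizer has the largest \emph{score} $\theta_c(i)-\varphi^s_i$ in $G_c\cap O_s$. Let $j\in G_c\cap O_s$ satisfy $x^s_j=y^c_j$. We find a coordinate of $G_c\cap O_s$ with a larger score.

\emph{The gap of $c$ is zero.} The exit $e_a$ is switched only at the end of the own steps of $a$, and stays closed while the later siblings of $a$ run. No call of gap zero covers it, so its score is at least $W+1-W=1$. If $j\in S_c\cup E_c$, then $c$ covers $j$ and $\varphi^s_j=2W+3$. Otherwise $j$ has offset zero. In both cases its score is at most zero.

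\emph{The gap is positive and $c$ is marked.} Let $c$ be the $r$th member of $\Lambda(a)$, and take $i$ from Lemma~\ref{lem:thinning}(a). As $i\notin I_a$, it is open at time $s$ and $x^s_i=u^a_i\ne y^c_i$. Thus $c$ does not cover $i$. No earlier call covers it either, since it avoids their sets $S_{c'}$ and is not an exit of $a$ or a sibling of $a$. Therefore $\varphi^s_i\le\beta_r-2$, and its score is at least $2W+4-\beta_r\ge W+4$. If $j\in S_c$, then $c$ covers $j$, whose score is at most $2W+3-\beta_r$. Otherwise the score of $j$ is at most $W+1$.

\emph{The call $c$ is unmarked.} Take $i$ from Lemma~\ref{lem:thinning}(b). No call covers it, and $x^s_i\ne y^c_i=z_i$, so its score is $2W+3$. If $j$ has offset $2W+3$, then $x^s_j=y^c_j=z_j$, and~\eqref{eq:open} gives $\varphi^s_j\ge2$. In every case the score of $j$ is at most $2W+2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
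Take the record fixed after Lemma~\ref{lem:exceptions}. By Lemma~\ref{lem:priorities} it has priorities bounded by $B=U(n+1)$, which is polynomial in $n$. Lemmas~\ref{lem:interpolation} and~\ref{lem:auso} give an AUSO with $O(x^t)=O_t$ for every $t$. Since the rule is deterministic, it repeats the recorded walk on this orientation. None of $x^1,\ldots,x^T$ is the sink, so the rule takes at least
\[
 T\ge K^L=2^{\kappa L}=2^{\Omega(\sqrt{n\log n})}
\]
steps. Finally, $1/(1-q)=(3B+2)T$ and $T\le2nK^L$, which gives the bound on $q$.
\end{proof}

\begin{corollary}[Rules that see the advantages]\label{cor:advantages}
Consider policy iteration on monotone contraction systems, with a deterministic switching rule that sees the exact advantages at all visited policies. On some system with $n$ states it takes $2^{\Omega(\sqrt{n\log n})}$ iterations.
\end{corollary}
\begin{proof}
Turn the rule into an improvement rule by telling it that each outgoing coordinate has advantage $1$ and every other coordinate has advantage $-1$. By Lemma~\ref{lem:interpolation}, these are the true advantages along the recorded walk.
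\end{proof}

\section{Walks with restarts}\label{sec:restart}

A \emph{restart} moves the walk to an arbitrary vertex, chosen with knowledge of the entire history. With unlimited restarts we recover the query model of~\cite{szabo2001}. The product construction of Schurr and Szab\'o~\cite{schurr2004} shows that a deterministic algorithm with a quasi-polynomial bound, if one exists, must restart $n/(\log n)^{O(1)}$ times.

\begin{theorem}\label{thm:restart}
Suppose that a deterministic algorithm reaches the sink of every AUSO of the $n$-cube using improvement steps and at most $\rho$ restarts, and let $m=\lfloor n/(\rho+1)\rfloor\ge2$. Then it visits $2^{\Omega(\sqrt{m\log m})}$ vertices on some AUSO.
\end{theorem}
\begin{proof}
Divide the coordinates into blocks $0,\ldots,\rho$, each of size at least $m$. Given an AUSO $\mathcal O_j$ on each block, let $\Phi_j$ be the face in which all blocks before $j$ are at their sinks. Orient the edges of block $j$ by $\mathcal O_j$ inside $\Phi_j$, and toward zero elsewhere. For each setting of the earlier blocks, block $j$ carries an AUSO that does not depend on the later blocks. The sink of any face is therefore determined one block at a time, and a directed cycle would give a cycle in the first block that it changes. Thus the result is an AUSO.

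Let stage $j$ be the part of the run after exactly $j$ restarts. We choose $\mathcal O_0,\mathcal O_1,\ldots$ in order, maintaining that no stage before $j$ visits $\Phi_j$. The run up to its first visit to $\Phi_j$ is independent of $\mathcal O_j,\ldots,\mathcal O_\rho$. If stage $j$ does not enter $\Phi_j$, choose $\mathcal O_j$ arbitrarily.

Otherwise the walk stays in $\Phi_j$ for the rest of that stage. Until block $j$ reaches its sink, all later blocks are oriented toward zero. The moves in block $j$ are then determined by the outgoing sets seen in that block. Omitting steps that leave the block unchanged, and continuing arbitrarily after the next restart, we obtain a deterministic improvement rule on block $j$. Choose $\mathcal O_j$ for this rule and its starting vertex by Theorem~\ref{thm:main}. If the walk in $\Phi_j$ reaches the sink of $\mathcal O_j$ during stage $j$, it has visited the claimed number of vertices, and we choose the remaining orientations arbitrarily. Otherwise the invariant holds for $j+1$. The algorithm reaches the global sink by the end of stage $\rho$, so the first alternative occurs for some $j$.
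\end{proof}

\section*{AI Use Statement}
This manuscript, including its proofs, was produced by Claude (Anthropic). The proofs have not been checked by a proof assistant.

\end{document}
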